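\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\K{{\mathcal K}}
\def\V{{\mathcal V}}
\def\M{\mathrm M}
\def\PP{\mathsf P}
\def\AV{\mathsf A}
\def\d{\mathrm d}
\def\ind{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Endpoint estimates for lacunary directional operators]{Endpoint estimates for lacunary directional operators in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a frame of $\R^n$ depend polynomially on $d$ lacunary parameters. We prove that the maximal operator over all parallelepipeds with edges along such a frame satisfies a global weak type $L\log^{n+d-1}L$ estimate, and that the exponent is optimal whenever the parameters are effective. In particular, Carbery's maximal operator along the directions $(2^{k_1},\dots,2^{k_n})$ is of weak type $L\log^{2n-2}L$, and no smaller power of the logarithm suffices. We also obtain a global endpoint theorem for multipliers of Marcinkiewicz type whose singular set is a lacunary arrangement of oblique hyperplanes. The proofs iterate a one-dimensional convexity inequality along a tree of Littlewood--Paley projections, in a weighted space built from the maximal function itself.
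\end{abstract}

\maketitle

\section{Introduction}
We study how lacunary directional operators on $\R^n$, $n\ge2$, behave near $L^1$. Put $\Phi_\sigma(t)\coloneqq t\log^\sigma(e+t)$. An operator $T$ is of \emph{weak type $L\log^\sigma L$} if
\[
|\{x\in\R^n:\,|Tf(x)|>\alpha\}|\lesssim\int_{\R^n}\Phi_\sigma\Big(\frac{|f|}{\alpha}\Big),\qquad\alpha>0.
\]
We call the exponent \emph{optimal} if this fails for every Young function that is $o(\Phi_\sigma)$ at infinity.

For operators tied to the coordinate axes the endpoint theory is well developed. The strong maximal operator is of weak type $L\log^{n-1}L$ by the theorem of Jessen, Marcinkiewicz and Zygmund \cite{JMZ}. Bakas and Parissis \cite{BP} have recently shown that $n$-parameter Marcinkiewicz multipliers map $L\log^{3n/2-1}L$ locally into $L^{1,\infty}$, and that this is sharp.

One of the main uses of the Marcinkiewicz theorem, however, concerns infinitely many directions. Nagel, Stein and Wainger \cite{NSW} derived from it the $L^p$-boundedness, for $p>1$, of maximal averages along a lacunary sequence of directions. Carbery \cite{Car} extended both results in order to treat
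\begin{equation}\label{eq:carbery}
\M_{\mathrm C}f(x)\coloneqq\sup_{k\in\Z^n}\sup_{r>0}\frac1{2r}\int_{-r}^r\big|f\big(x-s(2^{k_1},\dots,2^{k_n})\big)\big|\,\d s .
\end{equation}
These proofs are bootstrap arguments in $L^p$ and do not identify an endpoint. We show that, in every dimension, each lacunary parameter costs one logarithm.

Let $\K\subset\R^d$ be countable and let $G$ be a subgroup of $\R^d$. We assume that
\begin{equation}\label{eq:lac}
\sup_{a\in\R}\#\big(\{k\cdot\beta:\,k\in\K\}\cap[a,a+1]\big)<\infty\qquad\text{for each }\beta\in G.
\end{equation}
There are two models. In the \emph{integer case}, $\K\subset\Z^d$ and $G=\Z^d$. In the other, $d=1$, $G=\R$, and $2^{\K}$ is an arbitrary lacunary sequence. A \emph{lacunary vector} is a function
\[
v(k)=\sum_{\beta\in S}2^{k\cdot\beta}u_\beta,\qquad k\in\K,
\]
with $S\subset G$ finite and $u_\beta\in\R^n$. Given lacunary vectors $\mathbf v=(v_1,\dots,v_q)$, set
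\[
\M_{\mathbf v}f(x)\coloneqq\sup_{k\in\K}\ \sup_{t_1,\dots,t_q>0}\ \frac1{2^q}\int_{[-1,1]^q}\Big|f\Big(x-\sum_{i=1}^qs_it_iv_i(k)\Big)\Big|\,\d s .
\]
For $q=1$ these are averages over segments. When $v_1(k),\dots,v_q(k)$ is a basis, they are the averages over all parallelepipeds centered at $x$ with edges along that basis. The following is the main result.

\begin{theorem}\label{thm:main}
For any lacunary vectors $v_1,\dots,v_q$ in $\R^n$ with $d$ parameters, the operator $\M_{\mathbf v}$ is of weak type $L\log^{n+d-1}L$.
\end{theorem}

By the usual density argument, the corresponding parallelepipeds differentiate all functions that are locally in $L\log^{n+d-1}L$. The exponent cannot be improved when the $d$ parameters really move the frame. Recall that the \emph{flag} of a basis $v_1,\dots,v_n$ is the sequence of subspaces $\mathrm{span}(v_1,\dots,v_j)$, $1\le j<n$.

\begin{theorem}\label{thm:sharp}
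In the integer case with $q=n$, suppose that for all large $N$ there are $\gtrsim N^d$ parameters $k\in\K$, $|k|\le N$, for which $v_1(k),\dots,v_n(k)$ are bases with pairwise different flags. Then the exponent $n+d-1$ is optimal, and $\|\M_{\mathbf v}\|_{L^p\to L^p}\simeq(p-1)^{-(n+d)}$ as $p\to1^+$.
\end{theorem}

For the classical direction sets we obtain the following.

\begin{corollary}\label{cor:classical}
Let $n\ge2$.
\begin{enumerate}
\item[(i)] Carbery's operator \eqref{eq:carbery} is of weak type $L\log^\sigma L$ if and only if $\sigma\ge2n-2$.
\item[(ii)] The maximal operator over parallelepipeds with one edge in a direction $(2^{k_1},\dots,2^{k_n})$, and the others along $e_2,\dots,e_n$, is of weak type $L\log^{2n-2}L$. The exponent is optimal.
\item[(iii)] For the Nagel--Stein--Wainger directions $(\theta_j^{a_1},\dots,\theta_j^{a_n})$, with $\{\theta_j\}$ lacunary and $a_i\in\R$, the operator analogous to \textup{(ii)} is of weak type $L\log^nL$. The exponent is optimal if $\theta_j=2^{-j}$ and the $a_i$ are distinct integers.
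\end{enumerate}
\end{corollary}

Indeed, after normalizing the first coordinate we have $d=n-1$ in (i) and (ii), while $d=1$ in (iii). Only the necessity in (i) needs a separate example, which is given in \S\ref{sec:segments}. For segments we do not decide whether an iterated logarithm can be saved, and we claim no sharpness beyond (i).

We turn to multipliers. In the integer case, let $U$ be the set of nonzero values of $v_1,\dots,v_q$. Let $\mathcal O$ be the complement of the closure of $\bigcup_{y\in U}y^\perp$; we will see that it has full measure. A smooth function $m$ on $\mathcal O$, with values in a Hilbert space, is a \emph{Marcinkiewicz symbol for $U$} if
\begin{equation}\label{eq:symbol}
|(\eta\cdot\nabla)^jm(\xi)|\le C_j\Big(\sup_{y\in U}\frac{|y\cdot\eta|}{|y\cdot\xi|}\Big)^j,\qquad\xi\in\mathcal O,\quad\eta\in\R^n,\quad j\ge0.
\end{equation}
For $U=\{e_1,\dots,e_n\}$ this is the condition $|\xi^\gamma\partial^\gamma m(\xi)|\lesssim_\gamma1$. Any bounded function that is constant on each component of $\mathcal O$ is such a symbol.

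\begin{theorem}\label{thm:mult}
If $m$ is a Marcinkiewicz symbol for $U$, then $T_m$ is of weak type $L\log^{(n-1)(d+1)}L$, with a constant depending only on $\mathbf v$ and the $C_j$. For $U=\{e_n\}\cup\{e_i-2^ke_n:\,i<n,\ k\in\Z\}$, where $d=1$, the exponent $2n-2$ is optimal among estimates that are uniform over scalar symbols with given $C_j$.
\end{theorem}

For example, the rough Littlewood--Paley square function associated with the cones
\[
\{\xi:\ 2^{k_i}<|\xi_i/\xi_n|<2^{k_i+1}\ \text{for all } i<n\},\qquad k\in\Z^{n-1},
\]
is of weak type $L\log^{2n-2}L$. Theorem~\ref{thm:mult} does not contain the theorem of \cite{BP}, whose symbols are rougher and are singular along hyperplanes parallel to the axes.

The proof of Theorem~\ref{thm:main} has three parts. First, we dominate the maximal operator in a weighted $L^2$ space by a sum of squares of iterated Littlewood--Paley projections. These form a tree, since the direction of each projection depends on the scales of the earlier ones. For $n\ge3$ the hyperplanes $v(k)^\perp$ cross one another, and a single decomposition adapted to all of them has too many parameters; compare the exponents in Theorems~\ref{thm:main} and~\ref{thm:mult}. We therefore use a redundant tree in which each branch sees only one value of $k$. Second, we sum over the tree by a convexity inequality that loses one logarithm for each scale not determined by its predecessors. A computation with determinants shows that at most $n+d-1$ logarithms are lost. Third, we build the weight from the maximal function itself and close the estimate by absorption.

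\subsection{Background and history}
The planar theory began with Str\"omberg \cite{Str} and C\'ordoba and R.~Fefferman \cite{CF}. It was extended to lacunary sets of finite order by Sj\"ogren and Sj\"olin \cite{SS}, and the planar direction sets with bounded maximal operator are characterized in \cite{Bat,KLP}. In higher dimensions the $L^p$ theory is due to Nagel, Stein and Wainger \cite{NSW}, Carbery \cite{Car}, and Parcet and Rogers \cite{PR}; see also the survey \cite{DP}.

Near $L^1$, Str\"omberg observed that the planar lacunary basis differentiates no Orlicz class larger than $L\log^2L$; see \cite{DMR} for this and for results on sub-bases. Whether it differentiates a class $L\log^\sigma L$ is listed as open in \cite{DM}. We know of no sharp endpoint result for lacunary directions in dimension $n\ge3$, which is our main concern. The principle that logarithms count parameters goes back to Zygmund's conjecture on boxes with fixed axes, for which see the recent papers \cite{Rey,Mar}. For multipliers with lacunary singular sets, the sharp one-dimensional results are in \cite{TW,BCPV,BCDFPV}, and \cite{BP} treats their multiparameter version.

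Several ingredients are borrowed. As in \cite{BP,BCPV}, we iterate a one-parameter inequality related to that of Chang, Wilson and Wolff \cite{CWW}. Estimates for square functions on sublevel sets of maximal functions go back to Brossard \cite{Bro} and Merryfield \cite{Mer}, and were used for product endpoint bounds in \cite{CLLP}. Lemma~\ref{lem:entropy} is a Bellman function argument in the spirit of \cite{NTV,LO}, and Lemma~\ref{lem:LP} is a variant of the Gundy--Wheeden inequality \cite{GW}. The inclusion--exclusion identity \eqref{eq:incl} follows \cite{NSW,Car,PR}. The weight is produced by Rubio de Francia's iteration \cite{RdF}.

\subsection{Structure of the paper}
Section~\ref{sec:not} introduces paths, trees and weights, and Section~\ref{sec:1d} contains the one-dimensional estimates. The reduction to a tree is in Section~\ref{sec:tree} and the summation over it in Section~\ref{sec:sum}. The upper bounds of Theorems~\ref{thm:main} and~\ref{thm:mult} are proved in Sections~\ref{sec:main} and~\ref{sec:mult}. Section~\ref{sec:sharp} contains the examples.

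\section{Notation and preliminaries}\label{sec:not}
Implicit constants may depend on $n$, $d$, $\K$ and $\mathbf v$, and on the size of a tree and the constant of a weight, as defined below. The word \emph{bounded} has the same meaning. We write $m(D)$ for the multiplier operator with symbol $m$.

\subsection{Lacunary vectors}
A \emph{subsum} of a lacunary vector is obtained by keeping some of its terms. Let $\V$ be the finite list of all subsums of $v_1,\dots,v_q$, together with the constant vectors $e_1,\dots,e_n$. For $z\in\R^n$ put
\[
\AV_zf(x)\coloneqq\frac12\int_{-1}^1f(x-sz)\,\d s,\qquad\PP_zf(x)\coloneqq\int_\R f(x-sz)\,\frac{\d s}{\pi(1+s^2)} .
\]
We work with the operator
\[
\M f\coloneqq\sup_{k\in\K}\ \sup_{t}\ \Big(\prod_{v\in\V}\AV_{t_vv(k)}\Big)|f|,\qquad t_v\in2^\Z\cup\{0\}.
\]
The supremum is countable and $\M_{\mathbf v}f\le2^q\M f$. A vector is \emph{admissible} if it is a real multiple of some $v(k)$ with $v\in\V$ and $k\in\K$. A line spanned by such a vector is also called admissible.

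\begin{lemma}\label{lem:size}
Let $p(k)=\sum_{\beta\in S}c_\beta2^{k\cdot\beta}$, with $S\subset G$ finite and $c_\beta\in\R$. For each $k\in\K$, either $p(k)=0$ or $\log_2|p(k)|=k\cdot\beta+O_p(1)$ for some $\beta\in S$.
\end{lemma}

\begin{proof}
We use induction on $\#S$ and may assume that all $c_\beta\neq0$. If one of the numbers $k\cdot\beta$ exceeds all the others by a large constant, its term dominates. Otherwise some difference $h=k\cdot(\beta'-\beta)$ is bounded, and by \eqref{eq:lac} it takes finitely many values. Merging these two terms into $(c_\beta+2^hc_{\beta'})2^{k\cdot\beta}$ produces one of finitely many shorter sums.
\end{proof}

\subsection{Paths and trees}
Fix a nonnegative $\psi\in C_c^\infty((1/2,2))$ with $\sum_{j\in\Z}\psi(2^js)=1$ for $s>0$. Fix also $\widetilde\psi\in C_c^\infty((1/4,4))$ equal to $1$ on $[1/2,2]$.

A \emph{step} is a vector $z$ with $|z|\in2^\Z$, and we set $\Delta_z\coloneqq\psi(z\cdot D)$. If $\ell$ is a line through the origin, $\sum_{z\in\ell}$ denotes the sum over the steps on $\ell$, of both signs. Thus $\sum_{z\in\ell}\Delta_z=\mathrm{Id}$ on $L^2$. A \emph{path} is a finite, possibly empty, sequence of steps $\omega=(z_1,\dots,z_J)$, and
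\[
\Delta_\omega\coloneqq\Delta_{z_1}\cdots\Delta_{z_J},\qquad\PP_\omega\coloneqq\PP_{z_1}\cdots\PP_{z_J}.
\]
A \emph{tree of size $J$} is a set of paths of length at most $J$ such that, after any given initial segment, the possible next steps lie on at most $J$ lines. A union of boundedly many trees is a tree. Summing one step at a time, Plancherel's theorem gives, for every tree $\Omega$,
\begin{equation}\label{eq:planch}
\sum_{\omega\in\Omega}\|\Delta_\omega F\|_2^2\lesssim\|F\|_2^2 .
\end{equation}

A path is \emph{coherent} if there is a single $k\in\K$ such that each of its steps is a multiple of some $v(k)$, $v\in\V$. The operator $\PP_z$ has symbol $e^{-2\pi|z\cdot\xi|}$, so $\PP_{az}\PP_{bz}=\PP_{(|a|+|b|)z}$. Decomposing the Poisson kernel dyadically, we get
\begin{equation}\label{eq:PM}
\PP_\omega|f|\lesssim\M f\qquad\text{if $\omega$ is coherent.}
\end{equation}
We will also use Harnack's inequality
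\begin{equation}\label{eq:harnack}
\PP_zh(x-sz)\le2(1+s^2)\,\PP_zh(x),\qquad h\ge0.
\end{equation}

\subsection{Weights}
A \emph{weight} with constant $K$ is a function $w\ge1$, finite a.e., such that $\M w\le Kw$ a.e. We set
\[
\|F\|_w^2\coloneqq\int_{\R^n}|F|^2w^{-8}.
\]
Let $\M_z$ be the one-dimensional maximal operator along an admissible vector $z$, with $\M_0h=|h|$. On almost every line parallel to $z$ we have $w\in A_1$, and hence $w^{-8}\in A_9$, with bounded constants. Muckenhoupt's theorem \cite[Chapter 7]{Duo} therefore gives
\begin{equation}\label{eq:muck}
\int(\M_zh)^9w^{-8}\lesssim\int|h|^9w^{-8}.
\end{equation}

\section{Estimates in one direction}\label{sec:1d}
The first two lemmas let us treat $\|\cdot\|_w$ much like the unweighted $L^2$ norm, although $w^{-8}$ need not be an $A_2$ weight.

\begin{lemma}\label{lem:analytic}
Let $w$ be a weight and let $z_1,\dots,z_p$ be admissible vectors. Suppose that $F\in L^2$ has spectrum in $\{\xi:\,z_j\cdot\xi\ge0\text{ for all }j\}$. If $m\in C_c^\infty(\R^p)$ takes values in a Hilbert space, then
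\[
\Big\|\sup_t\big|m(t_1z_1\cdot D,\dots,t_pz_p\cdot D)F\big|\Big\|_w\lesssim\|F\|_w .
\]
The supremum is over any countable subset of $[0,\infty)^p$, and the constant is uniform for $m$ in a bounded subset of $C_c^\infty$.
\end{lemma}

\begin{proof}
Let $r=2/9$ and $y_j=t_jz_j$. If $y_j\ne0$, the restriction of $F$ to almost every line parallel to $y_j$ belongs to the Hardy space $H^2$. Hence $|\PP_{y_j}F|^r\le\PP_{y_j}(|F|^r)$; see \cite[Chapter II]{Gar}. The operators $\PP_{y_j}$ preserve the spectral condition, so $\PP\coloneqq\prod_j\PP_{y_j}$ satisfies $|\PP F|^r\le\PP(|F|^r)$.

Define a Schwartz function $\kappa$ by $\widehat\kappa(\sigma)=m(\sigma)e^{2\pi(\sigma_1+\dots+\sigma_p)}$. Then
\[
m(y_1\cdot D,\dots,y_p\cdot D)F(x)=\int_{\R^p}\kappa(s)\,\PP F\Big(x-\sum_js_jy_j\Big)\,\d s .
\]
By \eqref{eq:harnack} this is $\lesssim(\PP(|F|^r)(x))^{1/r}\lesssim(\M_{z_1}\cdots\M_{z_p}(|F|^r)(x))^{1/r}$. Since $2/r=9$, the lemma follows from \eqref{eq:muck}.
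\end{proof}

\begin{lemma}\label{lem:LP}
If $w$ is a weight, $\ell$ is an admissible line and $F\in L^2$, then
\[
\|F\|_w^2\lesssim\sum_{z\in\ell}\|\Delta_zF\|_w^2 .
\]
\end{lemma}

\begin{proof}
Let $\theta$ be smooth, odd, supported in $[-1/4,1/4]$ and positive on $(0,1/4)$. Then $\widehat\theta$ has no zeros in $(0,2]$, and we can choose $m_0\in C_c^\infty$ with $m_0\widehat\theta=1$ on $\supp\psi$. With $G_z\coloneqq m_0(z\cdot D)\Delta_zF$ we have $F=\sum_{z\in\ell}\widehat\theta(z\cdot D)G_z$.

If $w(x)\le\mu$, then $\PP_zw(x)\lesssim\mu$. By \eqref{eq:harnack}, $\PP_zw\le C\mu$ on the segment $x+[-1,1]z$. Consequently
\[
F=\sum_{z\in\ell}\widehat\theta(z\cdot D)\big(G_z\ind_{\{\PP_zw\le C\mu\}}\big)\qquad\text{a.e. on }\{w\le\mu\}.
\]
Since $\sum_{z\in\ell}|\widehat\theta(z\cdot\xi)|^2\lesssim1$, Plancherel's theorem yields
\[
\int_{\{w\le\mu\}}|F|^2\lesssim\sum_{z\in\ell}\int_{\{\PP_zw\le C\mu\}}|G_z|^2 .
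\]
Multiply by $\mu^{-8}$ and sum over $\mu=2^i$, $i\ge0$. By Jensen's inequality, $(\PP_zw)^{-8}\lesssim(\AV_zw)^{-8}\le\AV_z(w^{-8})$. Hence
\[
\|F\|_w^2\lesssim\sum_{z\in\ell}\int|G_z|^2(\PP_zw)^{-8}\lesssim\sum_{z\in\ell}\int_{-1}^1\|G_z(\cdot+sz)\|_w^2\,\d s .
\]
Finally, apply Lemma~\ref{lem:analytic} to $\Delta_zF$, with the symbols $m_0(\sigma)e^{2\pi is\sigma}$.
\end{proof}

Applied to coordinates, Lemma~\ref{lem:LP} also holds for Hilbert space valued $F$.

The next lemma is the source of the logarithms. For $t\ge0$ define
\[
\phi_{-1}(t)\coloneqq\frac1{(1+t)^2},\qquad\phi_0(t)\coloneqq\frac1{1+t},\qquad\phi_\nu(t)\coloneqq\sum_{i\ge0}\frac{(i+1)^{\nu-1}}{2^i+t}\quad(\nu\ge1).
\]
For $\nu\ge0$ we have $t^2\phi_\nu(t)\lesssim_\nu\Phi_\nu(t)$.

\begin{lemma}\label{lem:entropy}
Let $g,W\in L^2(\R^n)$ with $W\ge0$. For every step $z$ and every line $\ell$,
\begin{align}
\int|\Delta_zg|^2\phi_\nu(\PP_zW)&\lesssim\int|g|^2\phi_\nu(W),&&\nu\ge0,\label{eq:one}\\
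\sum_{z\in\ell}\int|\Delta_zg|^2\phi_\nu(\PP_zW)&\lesssim\int|g|^2\phi_{\nu+1}(W),&&\nu\ge-1.\label{eq:all}
\end{align}
\end{lemma}

\begin{proof}
For $\lambda>0$, the Cauchy--Schwarz inequality gives
\[
|\Delta_zg|^2\lesssim(\PP_z|g|)^2\le(\lambda+\PP_zW)\,\PP_z\Big(\frac{|g|^2}{\lambda+W}\Big),
\]
and \eqref{eq:one} follows. For \eqref{eq:all} it suffices to prove
\begin{equation}\label{eq:level}
\sum_{z\in\ell}\int_{\{\PP_zW\le\lambda\}}|\Delta_zg|^2\lesssim\int|g|^2\frac{\lambda}{\lambda+W}.
\end{equation}
Indeed, for $\nu\ge0$ we then use $(2^i+t)^{-1}\lesssim\sum_{j\ge i}2^{-j}\ind_{\{t\le2^j\}}$. For $\nu=-1$ we use $\phi_{-1}(t)\lesssim\sum_{j\ge0}4^{-j}\ind_{\{t\le2^j\}}$. By homogeneity we may take $\lambda=1$.

Put $\rho(t)\coloneqq t+\sqrt{1+t}\simeq1+t$ and $B(g,W)\coloneqq|g|^2/\rho(W)$. Let $X$ and $Y\ge0$ be integrable random variables with $\E B(X,Y)<\infty$, and let $\bar Y=\E Y$. We claim that $\mathcal G\coloneqq\E B(X,Y)-B(\E X,\bar Y)$ satisfies
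\begin{equation}\label{eq:gap}
\mathcal G\ge0,\qquad\text{and}\qquad(\E|X-\E X|)^2\lesssim\mathcal G\quad\text{if }\bar Y\le2.
\end{equation}
Write $\rho=\rho(Y)$ and $c=\E X/\E\rho$. Direct computation gives
\[
\mathcal G=\E\frac{|X-c\rho|^2}{\rho}+|\E X|^2\,\frac{\rho(\bar Y)-\E\rho}{\rho(\bar Y)\,\E\rho},\qquad
\rho(\bar Y)-\E\rho=\frac{\E\big(\sqrt{1+Y}-\sqrt{1+\bar Y}\big)^2}{2\sqrt{1+\bar Y}} .
\]
Thus $\mathcal G\ge0$. If $\bar Y\le2$, then $\E\rho\simeq\rho(\bar Y)\simeq1$. By Cauchy--Schwarz, $\E|X-c\rho|\lesssim\mathcal G^{1/2}$ and
\[
\E|\rho-\E\rho|\le3\,\E|Y-\bar Y|\lesssim(\rho(\bar Y)-\E\rho)^{1/2}.
\]
Since $\E|X-\E X|\le\E|X-c\rho|+|c|\,\E|\rho-\E\rho|$, the claim follows.

Now let $y$ be one of the two unit vectors on $\ell$. For $z=2^jy$ put $g_j=\PP_zg$ and $W_j=\PP_zW$. Then $g_{j+1}=\PP_zg_j$ and $W_{j+1}=\PP_zW_j\le2W_j$. Moreover,
\[
\Delta_zg(x)=\int\kappa(s)g_j(x-sz)\,\d s,\qquad\widehat\kappa(\sigma)=\psi(\sigma)e^{2\pi\sigma},
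\]
and $\kappa$ is a Schwartz function of mean zero. Apply \eqref{eq:gap} to $X=g_j(x-sz)$ and $Y=W_j(x-sz)$, where $s$ is distributed according to the Poisson kernel. Then $|\Delta_zg(x)|\lesssim\E|X-\E X|$. Integrating in $x$, we obtain
\[
\int_{\{W_j\le1\}}|\Delta_zg|^2\lesssim\int B(g_j,W_j)-\int B(g_{j+1},W_{j+1}).
\]
The right side telescopes in $j$. Since $\mathcal G\ge0$, we have $0\le\int B(g_j,W_j)\le\int B(g,W)<\infty$, and \eqref{eq:level} follows.
\end{proof}

\section{Domination by a tree of projections}\label{sec:tree}

\begin{proposition}\label{prp:tree}
There is a tree $\Omega$ of coherent paths such that, for every weight $w$ and every nonnegative $f\in L^2$,
\[
\|\M f\|_w^2\lesssim\sum_{\omega\in\Omega}\|\Delta_\omega f\|_w^2 .
\]
In particular, by \eqref{eq:planch} with $w=1$, the operator $\M$ is bounded on $L^2$.
\end{proposition}

\begin{proof}
We prove a more general statement. A \emph{configuration} consists of a nonempty set $\K'\subset\K$ and of $p$ \emph{edges}. An edge is a finite list of elements of $\V$, called \emph{blocks}, subject to two conditions.
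\begin{itemize}
\item Every sum of distinct blocks of one edge belongs to $\V$.
\item For each block $b$ there are an exponent $\beta_b$ of $b$ and a vector $\bar b\in\R^n$ such that $b(k)=2^{k\cdot\beta_b}\bar b$ for all $k\in\K'$.
\end{itemize}
Blocks with $\bar b=0$ are deleted. Let $E_i(k)$ be the sum of the blocks of the $i$th edge. For $m\in C_c^\infty(\R^p)$ set
\[
T^*F\coloneqq\sup_{k\in\K'}\ \sup_{t\in(2^\Z\cup\{0\})^p}\big|m(t_1E_1(k)\cdot D,\dots,t_pE_p(k)\cdot D)F\big| .
\]
We claim that there is a tree $\Omega$ of paths, each coherent with a parameter in $\K'$, such that
\begin{equation}\label{eq:claim}
\|T^*F\|_w^2\lesssim\sum_{\omega\in\Omega}\|\Delta_\omega F\|_w^2\qquad\text{for all }F\in L^2\text{ and all weights }w.
\end{equation}
The size of $\Omega$ and the constant may depend on $m$ and on the number of blocks, but not on $\K'$.

The proposition is the case in which $\K'=\K$, the edges are the elements of $\V$, and the blocks are their individual terms. Here we take $m=\widehat\varphi\otimes\dots\otimes\widehat\varphi$, where $\varphi\ge\ind_{[-1,1]}$ and $\widehat\varphi\in C_c^\infty$.

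We prove \eqref{eq:claim} by induction on the \emph{complexity}, which is the number of blocks minus the number of nonempty edges.

\subsection*{Complexity zero}
Each $E_i(k)$ is now a nonnegative multiple of a fixed vector $\bar b_i$. Split $F$ into at most $2^p$ pieces $F_\varepsilon$ according to the signs of the nonzero forms $\bar b_i\cdot\xi$. Lemma~\ref{lem:analytic}, applied with the vectors $\varepsilon_i\bar b_i$, gives $\|T^*F_\varepsilon\|_w\lesssim\|F_\varepsilon\|_w$. Apply Lemma~\ref{lem:LP} successively along the lines $\R\bar b_i$. For each resulting path, $\Delta_\omega F_\varepsilon$ equals either $\Delta_\omega F$ or $0$. This proves \eqref{eq:claim}.

\subsection*{The inductive step}
Suppose that the first edge has $r\ge2$ blocks, and that $\supp m\subset[-R,R]^p$. Choose $\vartheta\in C_c^\infty(\R)$ equal to $1$ on $[-2R,2R]$. Choose $\chi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ for $1/(2r)\le|s|\le2r$. With $b,b'$ running over the blocks of the first edge, put
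\begin{gather*}
m^0(\xi)\coloneqq m(t_1E_1(k)\cdot\xi,\dots,t_pE_p(k)\cdot\xi),\qquad
m^1(\xi)\coloneqq m^0(\xi)\prod_b\vartheta(t_1b(k)\cdot\xi),\\
\chi_{bb'}(\xi)\coloneqq\chi\Big(\frac{b(k)\cdot\xi}{b'(k)\cdot\xi}\Big),\qquad b\ne b'.
\end{gather*}
If $\chi_{bb'}(\xi)\ne1$ for all pairs, then $|E_1(k)\cdot\xi|\ge\frac12\max_b|b(k)\cdot\xi|$, and so $m^0(\xi)=m^1(\xi)$. Therefore $(m^0-m^1)\prod(1-\chi_{bb'})=0$ a.e. Expanding the product gives
\begin{equation}\label{eq:incl}
m^0=m^1+\sum_{\Gamma\ne\varnothing}(-1)^{\#\Gamma+1}\chi_\Gamma\,(m^0-m^1),\qquad\chi_\Gamma\coloneqq\prod_{(b,b')\in\Gamma}\chi_{bb'},
\end{equation}
where $\Gamma$ runs over the sets of pairs.

The multiplier $m^1$ belongs to the configuration in which the first edge is split into $r$ edges of one block each. Its symbol is $m(\sigma_1+\dots+\sigma_r,\dots)\prod_j\vartheta(\sigma_j)$. That configuration has smaller complexity, so the first term of \eqref{eq:incl} is covered by induction.

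Now fix $\Gamma$. Partition $\K'$ into sets $\K''$ according to the values of $k\cdot(\beta_b-\beta_{b'})$ for $(b,b')\in\Gamma$. On each $\K''$ the function $\chi_\Gamma$ does not depend on $k$; call it $\chi_{\K''}$. Also, on $\K''$ the blocks in each connected component of the graph $\Gamma$ can be merged into a single block. Thus, on $\K''$, both $m^0$ and $m^1$ belong to configurations of smaller complexity.

Bound the supremum over the sets $\K''$ by an $\ell^2$ sum, and apply the induction hypothesis to $\chi_{\K''}(D)F$. We obtain trees $\Omega(\K'')$ of bounded size such that the contribution of $\Gamma$ to $\|T^*F\|_w^2$ is
\[
\lesssim\sum_{\K''}\ \sum_{\omega'\in\Omega(\K'')}\|\chi_{\K''}(D)\Delta_{\omega'}F\|_w^2
\lesssim\sum_{\omega_0}\ \sum_{\K''}\ \sum_{\omega'\in\Omega(\K'')}\|\chi_{\K''}(D)\Delta_{\omega_0}\Delta_{\omega'}F\|_w^2 .
\]
In the last inequality we used Lemma~\ref{lem:LP} $r$ times, and $\omega_0=(z_b)_b$ runs over the paths with $z_b\in\R\bar b$.

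Write $b(k)=\gamma_bz_b$. If $\chi_{\K''}(D)\Delta_{\omega_0}\ne0$, then $|\gamma_b|\simeq|\gamma_{b'}|$ for $(b,b')\in\Gamma$. For a given $\omega_0$, this confines each $k\cdot(\beta_b-\beta_{b'})$ to an interval of bounded length. By \eqref{eq:lac}, only boundedly many sets $\K''$ occur. For these, $\chi_{\K''}$ agrees on the spectrum of $\Delta_{\omega_0}$ with the function
\[
\prod_b\widetilde\psi(\sigma_b)\prod_{(b,b')\in\Gamma}\chi\Big(\frac{\gamma_b\sigma_b}{\gamma_{b'}\sigma_{b'}}\Big)
\]
of the variables $\sigma_b=z_b\cdot\xi$. These functions form a bounded subset of $C_c^\infty(\R^r)$, so Lemma~\ref{lem:analytic} allows us to remove $\chi_{\K''}(D)$.

The concatenations $(\omega_0,\omega')$ that remain form a tree, and each occurs boundedly many times. Each is coherent, with the parameter of $\omega'$, because $\R\bar b=\R b(k)$ for all $k\in\K'$. Taking the union of the trees over the terms of \eqref{eq:incl} completes the induction.
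\end{proof}

\section{Summation over a tree}\label{sec:sum}
Call a path \emph{full} if its first $n$ steps lie on $\R e_1,\dots,\R e_n$ and $\Delta_\omega\ne0$. A full path $\omega=(z_j)$ defines a norm on $\R^n$ by
\[
|z|_\omega\coloneqq\inf\Big\{\sum_j|\gamma_j|:\ z=\sum_j\gamma_jz_j\Big\}.
\]

\begin{lemma}\label{lem:short}
Let $\omega$ be a full path with admissible steps, and let $z$ be a step with $\Delta_z\Delta_\omega\ne0$. Then $|z|_\omega\ge1/4$. If $|z|_\omega\lesssim1$, then $\|\Delta_z\Delta_\omega F\|_w\lesssim\|\Delta_\omega F\|_w$ for all $F\in L^2$.
\end{lemma}

\begin{proof}
There is a $\xi$ for which $z\cdot\xi$ and all $z_j\cdot\xi$ lie in $[1/2,2]$. Hence $1/2\le z\cdot\xi\le2|z|_\omega$. For the second assertion, write $z=\sum_j\gamma_jz_j$ with bounded coefficients, and apply Lemma~\ref{lem:analytic} with the symbol $\psi(\sum_j\gamma_j\sigma_j)\prod_j\widetilde\psi(\sigma_j)$.
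\end{proof}

A \emph{basis} of a full path is a choice of $n$ of its steps whose determinant has maximal modulus. By Cramer's rule and Lemma~\ref{lem:short}, the coefficients $\gamma_1,\dots,\gamma_n$ of any step of the path in such a basis satisfy
\begin{equation}\label{eq:cramer}
\frac1{4n}\le\max_i|\gamma_i|\le1 .
\end{equation}
For $j>n$ we say that the step $z_j$ is \emph{long} if $|z_j|_{(z_1,\dots,z_{j-1})}>8n$. A full path is \emph{reduced} if it has length $n$ or its last step is long.

\begin{lemma}\label{lem:count}
For each $J$ there are finitely many subspaces of $\R^{J-1}$, each of dimension at most $n+d-1$, with the following property. If $(z_1,\dots,z_J)$ is reduced and coherent, then $(\log_2|z_1|,\dots,\log_2|z_{J-1}|)$ lies at bounded distance from one of them.
\end{lemma}

\begin{proof}
The case $J=n$ is trivial, so let $J>n$. Write $z_j=\pm2^{c_j}y_j(k)$, with $y_j\in\V$ and $c_j\in\R$. Let $z_{j_1},\dots,z_{j_n}$ be a basis of $(z_1,\dots,z_{J-1})$, and let $\gamma_i(z_j)$ be the coefficients of $z_j$ in it. Below, $\beta,\beta',\beta''$ belong to a fixed finite subset of $G$.

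Determinants of elements of $\V$ are sums of the kind considered in Lemma~\ref{lem:size}. By Cramer's rule, every nonzero coefficient therefore satisfies
\begin{equation}\label{eq:coef}
\log_2|\gamma_i(z_j)|=c_j-c_{j_i}+k\cdot\beta+O(1).
\end{equation}
The same lemma, applied to the coordinates of $y_j$, gives $\log_2|z_j|=c_j+k\cdot\beta'+O(1)$. By \eqref{eq:cramer}, for each $j<J$ there is an $i$ with
\[
\log_2|z_j|=c_{j_i}+k\cdot(\beta'-\beta)+O(1).
\]
So, up to a bounded error, the vector in the statement is the image of
\[
\pi\coloneqq(k,c_{j_1},\dots,c_{j_n})\in\R^{d+n}
\]
under one of finitely many linear maps.

It remains to use that $z_J$ is long. Order its coefficients so that $|\gamma_1|\ge|\gamma_2|\ge\cdots$. Then $|\gamma_1|>8$. Evaluating $z_J=\sum_i\gamma_iz_{j_i}$ at a point of the spectrum of the path gives $|\gamma_1|/2\le2+2n|\gamma_2|$. Hence $|\gamma_1|\simeq|\gamma_2|$, and \eqref{eq:coef} yields $c_{j_1}-c_{j_2}=k\cdot\beta''+O(1)$. Thus $\pi$ lies at bounded distance from one of finitely many hyperplanes of $\R^{d+n}$.
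\end{proof}

\begin{proposition}\label{prp:sum}
Let $\Omega$ be a tree of coherent paths, let $f\in L^2$, and let $w$ be a weight with $w^4\ge\M f$. Then
\[
\sum_{\omega\in\Omega}\|\Delta_\omega f\|_w^2\lesssim\int\Phi_{n+d-1}(|f|).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:LP} we may insert $n$ steps on the coordinate axes at the start of every path. After discarding the paths with $\Delta_\omega=0$, we may thus assume that all paths are full.

Cut each path after its last long step, or after step $n$ if it has none. By Lemma~\ref{lem:short}, this decreases $\|\Delta_\omega f\|_w$ by at most a bounded factor. Each deleted step lies on one of boundedly many lines, and its norm relative to the preceding steps is in $[1/4,8n]$. Hence each reduced path arises boundedly many times, and we may assume that all paths are reduced.

Splitting $\Omega$ into boundedly many classes, we may also assume that all paths have the same length $J$ and correspond to the same subspace $E$ of Lemma~\ref{lem:count}. Call an index $j<J$ \emph{free} if the coordinate $x_j$, restricted to $E$, is not a linear combination of $x_1,\dots,x_{j-1}$. There are exactly $\dim E\le n+d-1$ free indices. If $j$ is not free, the earlier steps determine $\log_2|z_j|$ up to $O(1)$, so they leave only boundedly many choices for $z_j$.

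Let $\Omega_j$ be the set of initial segments of length $j$, and put
\[
S_j(\nu)\coloneqq\sum_{\omega\in\Omega_j}\int|\Delta_\omega f|^2\,\phi_\nu(\PP_\omega|f|).
\]
By \eqref{eq:PM} we have $w^{-8}\le\max(1,\M f)^{-2}\lesssim\phi_{-1}(\PP_\omega|f|)$. Thus the sum to be estimated is $\lesssim S_J(-1)$.

Apply Lemma~\ref{lem:entropy} with $g=\Delta_\omega f$ and $W=\PP_\omega|f|$, for each $\omega\in\Omega_{j-1}$. Inequality \eqref{eq:all} gives $S_j(\nu)\lesssim S_{j-1}(\nu+1)$ for every $j$ and every $\nu\ge-1$. When $j<J$ is not free and $\nu\ge0$, inequality \eqref{eq:one} gives $S_j(\nu)\lesssim S_{j-1}(\nu)$. Therefore
\[
S_J(-1)\lesssim S_{J-1}(0)\lesssim S_0(\dim E)=\int|f|^2\phi_{\dim E}(|f|)\lesssim\int\Phi_{n+d-1}(|f|).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
For $f\in L^2$ put
\[
\mathcal B(f)\coloneqq\sup_{\mu\ge1}\mu\,|\{\M f>\mu\}|.
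\]
This is finite because $\M$ is bounded on $L^2$. Let $K\coloneqq2\|\M\|_{L^2\to L^2}$ and define
\begin{equation}\label{eq:weight}
h\coloneqq(\M f)^{1/4}\ind_{\{\M f>1\}},\qquad w\coloneqq1+\sum_{j\ge0}K^{-j}\M^jh .
\end{equation}
Then $w$ is a weight with constant $K$, and $w^4\ge\M f$. Also $\|w-1\|_2^2\le4\|h\|_2^2\lesssim\mathcal B(f)$, so that
\begin{equation}\label{eq:wlevel}
|\{w>\Lambda\}|\lesssim\Lambda^{-2}\mathcal B(f),\qquad\Lambda\ge2 .
\end{equation}

By monotone convergence we may assume that $f\ge0$ is bounded and has compact support. Write $\Phi=\Phi_{n+d-1}$. Propositions~\ref{prp:tree} and~\ref{prp:sum} give $\|\M f\|_w^2\lesssim\int\Phi(f)$. Hence
\[
|\{\M f>1\}|\le|\{w>\Lambda\}|+\Lambda^8\|\M f\|_w^2\le C\Lambda^{-2}\mathcal B(f)+C\Lambda^8\int\Phi(f),
\]
with $C$ independent of $f$ and $\Lambda$.

Apply this to $f/\mu$, where $\mu\ge1$. Since $\mathcal B(f/\mu)\le\mathcal B(f)/\mu$ and $\Phi(t/\mu)\le\Phi(t)/\mu$, we obtain
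\[
\mathcal B(f)\le C\Lambda^{-2}\mathcal B(f)+C\Lambda^8\int\Phi(f).
\]
Choosing $\Lambda$ large and absorbing the first term, we conclude that
\begin{equation}\label{eq:B}
\mathcal B(f)\lesssim\int\Phi_{n+d-1}(|f|).
\end{equation}
Applied to $f/\alpha$, this proves the theorem. \qed

The upper bound for the $L^p$ norm in Theorem~\ref{thm:sharp} follows. Split $f$ at height $\alpha/2$ and integrate the distribution function. For $1<p\le2$ this gives
\[
\|\M f\|_p^p\lesssim\|f\|_p^p\int_1^\infty\Phi_{n+d-1}(t)\,t^{-p-1}\,\d t\lesssim(p-1)^{-(n+d)}\|f\|_p^p .
\]

\section{The multiplier estimate}\label{sec:mult}
We now prove the upper bound in Theorem~\ref{thm:mult}, for $f\in L^2$. Consider the lacunary vectors
\[
(k^{(1)},\dots,k^{(n-1)})\longmapsto v_i(k^{(j)}),\qquad1\le i\le q,\quad1\le j\le n-1,
\]
which have $(n-1)d$ parameters. In this section the operator $\M$, weights and coherence refer to this larger family. Every value $b(k)$ of a subsum $b$ of some $v_i$ is admissible for it.

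\subsection{A decomposition adapted to all the hyperplanes}
We build paths in rounds. In round $0$ we choose one step on each coordinate axis.

In round $r\ge1$ we consider the pairs $(b,k)$, where $b$ is a subsum of some $v_i$ with $r$ terms and $b(k)\ne0$. Such a pair is \emph{resonant} if $r=1$, or if $b$ splits into two subsums $b',b''$ such that $(b',k)$ and $(b'',k)$ are resonant and
\begin{equation}\label{eq:res}
2^{-10}\le\gamma(b',k)/\gamma(b'',k)\le2^{10},
\end{equation}
where $\gamma$ has been defined in earlier rounds. On each line spanned by $b(k)$, for a resonant pair with $r$ terms, we append one step. We denote it by $z(b,k)$ and put $\gamma(b,k)\coloneqq|b(k)|/|z(b,k)|$. For $r\ge2$ we fix one splitting as above. The \emph{ancestors} of $(b,k)$ are $z(b',k)$, $z(b'',k)$ and the ancestors of $(b',k)$ and $(b'',k)$.

We observe the following.
\begin{itemize}
\item[$(*)$] Given a bounded list of steps, only boundedly many lines can be spanned by resonant pairs all of whose ancestors belong to the list.
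\end{itemize}
Indeed, the vector $2^{-k\cdot\beta}b(k)$, where $\beta$ is an exponent of $b$, depends only on the differences of the numbers $k\cdot\beta$ over the exponents of $b$. By induction on $r$, these differences take boundedly many values within $b'$ and within $b''$. Then \eqref{eq:res} leaves boundedly many values for a difference between $b'$ and $b''$.

Let $\Omega$ be the set of all paths obtained after the last round. By $(*)$ it is a tree, and $\sum_{\omega\in\Omega}\Delta_\omega=\mathrm{Id}$ by construction. Repeated use of Lemma~\ref{lem:LP} gives, for every weight $w$,
\[
\|T_mf\|_w^2\lesssim\sum_{\omega\in\Omega}\|\Delta_\omega T_mf\|_w^2 .
\]
From now on we keep only the paths with $\Delta_\omega\ne0$.

Fix $\omega=(z_j)\in\Omega$ and $y=v_i(k)\in U$. Start from the individual terms of $v_i$. Merge two subsums whenever they satisfy \eqref{eq:res}, and discard those that vanish at $k$. When this process stops, we have $y=\sum\pm\gamma_jz_j$, where the positive numbers $\gamma_j$ that occur differ pairwise by a factor greater than $2^{10}$. The largest term therefore dominates on the open set
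\[
\mathcal C_\omega\coloneqq\{\xi:\ 1/4<z_j\cdot\xi<4\text{ for all }j\},
\]
and we get
\[
y\cdot\xi\ne0,\qquad\frac{|y\cdot\eta|}{|y\cdot\xi|}\le10\max_j|z_j\cdot\eta|,\qquad\xi\in\mathcal C_\omega,\quad\eta\in\R^n .
\]
In particular $\mathcal C_\omega\subset\mathcal O$, so $\mathcal O$ has full measure.

Let $b_1,\dots,b_n$ be a basis of $\omega$. By \eqref{eq:symbol} and \eqref{eq:cramer}, the function $m(\xi)\prod_j\widetilde\psi(z_j\cdot\xi)$, written in the variables $b_i\cdot\xi$, lies in a bounded subset of $C_c^\infty$. Lemma~\ref{lem:analytic} now yields
\begin{equation}\label{eq:Ttree}
\|T_mf\|_w^2\lesssim\sum_{\omega\in\Omega}\|\Delta_\omega f\|_w^2 .
\end{equation}

\subsection{Passing to coherent paths}
Apply \eqref{eq:cramer} to the first step $z_1$ of $\omega$. It shows that one of the basis vectors, say $b_n$, is a combination of $z_1,b_1,\dots,b_{n-1}$ with bounded coefficients. Each of $b_1,\dots,b_{n-1}$ is a coordinate step or has the form $z(b,k)$ for a resonant pair, which we fix.

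Let $\omega^\flat$ be the subsequence of $\omega$ formed by the coordinate steps, by $b_1,\dots,b_{n-1}$, and by the ancestors of these pairs. It involves at most $n-1$ values of $k$, so it is coherent. By $(*)$, the paths $\omega^\flat$ form a tree.

Every step $z$ of $\omega$ satisfies $1/4\le|z|_{\omega^\flat}\lesssim1$. Lemma~\ref{lem:short} gives $\|\Delta_\omega f\|_w\lesssim\|\Delta_{\omega^\flat}f\|_w$. Since $\Omega$ is a tree, the same two-sided bound shows that each $\omega^\flat$ arises from boundedly many $\omega$.

Take for $w$ the weight \eqref{eq:weight}, and let $\sigma=n+(n-1)d-1=(n-1)(d+1)$. By \eqref{eq:Ttree} and Proposition~\ref{prp:sum}, $\|T_mf\|_w^2\lesssim\int\Phi_\sigma(|f|)$. Together with \eqref{eq:wlevel} and \eqref{eq:B} this gives
\[
|\{|T_mf|>1\}|\le|\{w>2\}|+2^8\|T_mf\|_w^2\lesssim\int\Phi_\sigma(|f|),
\]
which is the desired estimate. \qed

\section{Sharpness}\label{sec:sharp}

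\subsection{Proof of Theorem~\ref{thm:sharp}}\label{sec:boxes}
For every large integer $Y$ we construct centered parallelepipeds $R$ with edges along the given bases, each containing the unit ball, such that
\begin{equation}\label{eq:union}
|R|\simeq2^Y,\qquad\Big|\bigcup R\Big|\gtrsim Y^{n+d-1}2^Y .
\end{equation}
This suffices. Indeed, if $f$ is the indicator of the unit ball, then $\M_{\mathbf v}f\gtrsim2^{-Y}$ on $\bigcup R$, which proves that the exponent is optimal. Moreover,
\[
\|\M_{\mathbf v}f\|_p^p\gtrsim\sum_YY^{n+d-1}2^{-(p-1)Y}\gtrsim(p-1)^{-(n+d)}.
\]

Apply Lemma~\ref{lem:size} to the determinants formed from the vectors $v_i(k)$, $v_i(k')$ and $e_i$. We find an integer $C_1\ge1$ with the following properties, for all parameters $|k|,|k'|\le N$ as in the hypothesis.
\begin{itemize}
\item The lengths $|v_i(k)|$ and the modulus of $\det(v_1(k),\dots,v_n(k))$ lie in $[2^{-C_1N},2^{C_1N}]$.
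\item The set $\sum_i[-1,1]v_i(k)$ contains the centered ball of radius $2^{-C_1N}$.
\item The distance from $v_i(k)$ to $\mathrm{span}(v_1(k'),\dots,v_j(k'))$ is either $0$ or at least $2^{-C_1N}$.
\end{itemize}
Put $H=2C_1+2$ and $N=\lfloor Y/(10n^2H)\rfloor$. For each such $k$, choose dyadic numbers $t_2,\dots,t_n$ with
\[
(n-i+1)HN\le\log_2t_i\le(n-i+1)HN+N .
\]
Then choose a dyadic $t_1$ so that $R_{k,t}\coloneqq\sum_i[-t_i,t_i]v_i(k)$ has volume in $[2^Y,2^{Y+1})$. For large $Y$ we have $t_1\ge2^{nHN}$. This produces $\simeq N^{n+d-1}$ parallelepipeds, all containing the unit ball.

For fixed $k$, the corners $\{\sum_is_iv_i(k):\,t_i/2<s_i\le t_i\}$ are pairwise disjoint, and each has measure $4^{-n}|R_{k,t}|$. If $k\ne k'$, there are $i\le j<n$ such that $v_i(k)\notin F\coloneqq\mathrm{span}(v_1(k'),\dots,v_j(k'))$. The set $R_{k',t'}$ lies within distance $n2^{C_1N}t'_{j+1}$ of $F$. Slicing $R_{k,t}$ parallel to $v_i(k)$, we obtain
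\[
|R_{k,t}\cap R_{k',t'}|\le n2^{2C_1N}\frac{t'_{j+1}}{t_i}\,|R_{k,t}|\le n2^{-N}|R_{k,t}| .
\]
Since there are only polynomially many parallelepipeds, these overlaps are negligible, and \eqref{eq:union} follows. \qed

\subsection{The lower bound in Theorem~\ref{thm:mult}}
Apply the preceding construction to $v_i(k)=e_i-2^{k_i}e_n$ for $i<n$, and $v_n=e_n$, with $k\in\Z^{n-1}$. The flags are distinct, so \eqref{eq:union} holds with exponent $2n-2$. Put
\[
m_{k,t}(\xi)\coloneqq\prod_{i=1}^n\psi(t_iv_i(k)\cdot\xi).
\]
On the support of $m_{k,t}$ we have $|\xi_i/\xi_n-2^{k_i}|\le4t_n/t_i\le2^{2-3N}$. Thus $\xi$ determines $k$, and then determines $t$ up to boundedly many choices. It follows that all the sums $m=\sum\pm m_{k,t}$ satisfy \eqref{eq:symbol} uniformly.

Let $f$ be a Schwartz function with $\widehat f(\xi)=1$ for $|\xi|\le2n$. This ball contains all the supports, so $|T_{m_{k,t}}f|\gtrsim2^{-Y}$ on $cR_{k,t}$ for a fixed $c>0$. For random signs, at each point of $\bigcup cR_{k,t}$ we have $|T_mf|\gtrsim2^{-Y}$ with probability at least $1/2$. For some choice of signs, this inequality therefore holds on a set of measure $\gtrsim Y^{2n-2}2^Y$. On the other hand, convexity gives $\int\Psi(C2^Y|f|)\lesssim\Psi(C'2^Y)$ for every Young function $\Psi$. Hence the exponent is optimal. \qed

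\subsection{The lower bound for Carbery's operator}\label{sec:segments}
Let $N$ be large, let $Q$ be a power of $2$ with $N^{2n-2}\le Q<2N^{2n-2}$, and let $\lambda=2Q$. Consider the Fej\'er kernel
\[
F(s)\coloneqq\sum_{|j|<Q}\Big(1-\frac{|j|}Q\Big)e^{2\pi ijs},
\]
and the sets
\[
B\coloneqq\{0,\dots,N-1\},\qquad A_i\coloneqq\{2N(iN+\tau):\,0\le\tau<N\},\qquad2\le i\le n.
\]
On $\mathbb T^n$ define
\[
f(x)\coloneqq\prod_{i=2}^n\Big(\prod_{a\in A_i}F(\lambda^ax_1)\prod_{b\in B}F(\lambda^bx_i)\Big)\ge0 .
\]
A sum $\sum_ej_e\lambda^e$ with integer coefficients $|j_e|<\lambda$ vanishes only if all $j_e=0$. Hence $\int f=1$. Also $\log\|f\|_\infty\lesssim N\log N$.

For each of the $N^{2n-2}$ choices of pairs $(a_i,b_i)\in A_i\times B$, $2\le i\le n$, take the integer direction $v=(1,\lambda^{a_2-b_2},\dots,\lambda^{a_n-b_n})$. The average $\AV_vf$ retains exactly the frequencies of $f$ that are orthogonal to $v$. The exponents $a_i-b_i+b$, for $2\le i\le n$ and $b\in B$, are pairwise distinct, and they belong to $\bigcup_jA_j$ only when $b=b_i$. By the uniqueness of expansions just noted,
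\[
\AV_vf(x)=\prod_{i=2}^n(F*F)(\lambda^{b_i}x_i-\lambda^{a_i}x_1).
\]
Therefore $\AV_vf\gtrsim Q^{n-1}$ on the set
\[
S_v\coloneqq\Big\{x\in\mathbb T^n:\ \mathrm{dist}(\lambda^{b_i}x_i-\lambda^{a_i}x_1,\Z)\le\frac1{8Q}\ \text{ for }2\le i\le n\Big\},
\]
which has measure $(4Q)^{1-n}$.

Different choices give different directions $v$. If $v\ne v'$, then $S_v\cap S_{v'}$ is constrained by $n$ linearly independent integer forms, so $|S_v\cap S_{v'}|\le(4Q)^{-n}$. By the choice of $Q$,
\[
\Big|\bigcup_vS_v\Big|\gtrsim N^{2n-2}Q^{1-n}.
\]
Suppose that $\M_{\mathrm C}$ is of weak type $L\log^\sigma L$. Apply this at a level $\simeq Q^{n-1}$ to the periodic extension of $f$, restricted to larger and larger cubes. In the limit we obtain
\[
N^{2n-2}Q^{1-n}\lesssim Q^{1-n}(N\log N)^\sigma .
\]
Letting $N\to\infty$ gives $\sigma\ge2n-2$, which completes the proof of Corollary~\ref{cor:classical}. \qed

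\end{document}
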